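\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\para}[1]{\par\medskip\refstepcounter{thm}\noindent\textbf{\thethm\ #1}\ }
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\sB}{\mathsf B}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Product Systems on Prescribed Modules\\ and $E_0$-Semigroups on II$_1$ Factors}
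\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that a continuous product system $(E_t)_{t\ge0}$ over a factor comes from an $E_0$-semigroup on the operators of a given module $F$ if and only if $F\odot E_1\cong F$. In particular, Arveson's existence theorem holds for every II$_1$ factor with separable predual, without stabilization: the product systems of its $E_0$-semigroups are exactly the continuous ones with fibres of dimension one. It follows that $E_0$-semigroups on II$_1$ factors can be amplified by arbitrary positive numbers, and that every cocycle action of $\R$ on such a factor can be perturbed to a flow. We also show that every full correspondence over an arbitrary $C^*$-algebra comes from a unital endomorphism. This settles the remaining case of a problem of Skeide.
\end{abstract}

\section{Introduction}

Let $F$ be a strongly full $W^*$-module over a von Neumann algebra $\cB$. An $E_0$-semigroup $\vt$ on the algebra $\sB^a(F)$ of adjointable operators determines a product system $E^\odot=(E_t)_{t\ge0}$ of correspondences over $\cB$, together with associative identifications
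\begin{equation}\label{basic}
F=F\odot E_t,\qquad\qquad \vt_t(a)=a\odot\id_{E_t}.
\end{equation}
The existence problem asks for the way back from $E^\odot$ to $\vt$. For a single correspondence this is Problem 1 of Skeide \cite{Ske09}. That paper and its sequels solve the problem for \emph{some} module $F$, and in the $C^*$-case under a countability hypothesis. Two questions remain.

\medskip\noindent\textbf{Problem A.}
Given a continuous product system $E^\odot$ \emph{and} a module $F$, decide whether $E^\odot$ comes from an $E_0$-semigroup on $\sB^a(F)$. In particular, find the product systems that come from $E_0$-semigroups on $\cB$ itself.

\medskip\noindent\textbf{Problem B.}
Decide whether every full correspondence over an arbitrary $C^*$-algebra is the multiplicity correspondence of a strict unital endomorphism.

\medskip
Our main result, Theorem \ref{main}, solves Problem A for all factors with separable predual: \emph{the evident necessary condition $F\odot E_1\cong F$ is sufficient.} The new case is that of a module of finite dimension over a II$_1$ factor. Theorem \ref{Cstar} answers Problem B in the affirmative. Its proof is short and independent of the rest.

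\medskip
Powers \cite{Pow88} began the study of $E_0$-semigroups, both on $\sB(H)$ and on II$_1$ factors. For $\sB(H)$, Arveson proved that the product system is a complete invariant \cite{Arv89} and that every product system occurs \cite{Arv90}. For II$_1$ factors the first half is due to Alevras \cite{Ale04}; see Margetts and Srinivasan \cite{MS13} for further invariants. Skeide \cite{Ske16} obtained both halves for general von Neumann algebras, but up to stabilization. The reason lies in the construction. If one merely chooses isomorphisms $F\odot E_t\cong F$, associativity fails by a 2-cocycle. The known remedy \cite{Ske06,Ske16} replaces $F$ by a direct integral like $\int_0^1F\odot E_t\,dt$. Over a II$_1$ factor this module has infinite dimension, and the semigroup acts on a II$_\infty$ factor.

When the $E_t$ are Morita equivalences, Problem A is the vanishing problem for 2-cocycles of $\R$. Vanishing on properly infinite algebras goes back to Sutherland \cite{Sut80}. Masuda and Tomatsu \cite[Theorem 5.5]{MT16} proved it in the presence of the Rohlin property, and Popa \cite{Pop21} proved the analogue for free cocycle actions of countable amenable groups on arbitrary II$_1$ factors. Houdayer and Marrakchi \cite{HM26} recently obtained approximate vanishing of 1-cocycles for flows with full Connes spectrum on II$_1$ factors. Our proof of Theorem \ref{main} uses none of these results. It treats proper endomorphisms and automorphisms together, and it has no hypothesis of outerness, amenability or Connes spectrum. Problem B was solved in \cite{Ske09} for unital algebras and left open there in general; \cite{Ske09a} treats $\sigma$-unital algebras.

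Problem A reduces to finding a cocycle perturbation of a trace-preserving $E_0$-semigroup that fixes a finite projection. For a projection in the domain of the generator $\delta$, this is easy by an observation of Connes \cite{Con81}. But we have no such projection to start from. So we take a self-adjoint $h$ in the domain and try to fix one of its spectral projections. The obstacle is the part $v$ of $\delta h$ that commutes with $h$, because inner perturbations of $\delta$ do not change it. We call $v$ the \emph{velocity} of $h$, after the asymptotic velocity of an ergodic Schr\"odinger operator (see, for instance, \cite{GK20}). We show that in a factor the generic $h$ has no velocity away from its kernel. Indeed, invariance of the trace forces positive and negative velocities to balance at each spectral value of $h$. In a factor they can be coupled, and a small perturbation of $h$ then scatters one into the other. The main work is to find a coupling that varies slowly enough under the semigroup.

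\medskip
Section \ref{pre} contains the reduction to projections. Section \ref{vel} shows that vanishing velocity suffices. The coupling is built in Section \ref{coup}, and Section \ref{gen} uses it to remove the velocity. Problem A is solved in Section \ref{fac} and Problem B in Section \ref{cst}. Section \ref{rep} gives the counterpart of the main theorem for representations.

\bigskip\noindent\textbf{Notation and conventions.}

\para{}
Outside Section \ref{cst}, von Neumann algebras have separable predual, modules are countably generated $W^*$-modules, and $\odot$ is their $W^*$-tensor product. An \emph{$E_0$-semigroup} is a pointwise $\sigma$-weakly continuous semigroup $(\vt_t)_{t\ge0}$ of normal unital endomorphisms. Automorphisms are allowed. A \emph{cocycle} is a $*$-strongly continuous family with $c_{s+t}=c_s\vt_s(c_t)$. If $u$ is a unitary cocycle, then $\vt$ and $(\Ad u_t\circ\vt_t)$ are called \emph{cocycle equivalent}.

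\para{}\label{smooth}
In Sections \ref{vel}--\ref{gen}, $N$ is a factor of type II with trace $\tau$, and $\vt$ is an $E_0$-semigroup on $N$ with $\tau\circ\vt_t=\tau$. We write $\|\cdot\|_q$ for the norm of $L^q=L^q(N,\tau)$ and $\|\cdot\|$ for the operator norm. On $L^2$ the $\vt_t$ form a strongly continuous semigroup of isometries. Its generator is $\delta$, and $\cD$ is the domain of $\delta$ with the graph norm. An element $x$ is \emph{smooth} if $\delta^nx$ exists and lies in $N\cap L^2$ for all $n\ge0$. The smooth elements form a $*$-algebra. It is dense in $\cD$, since it contains $\int\rho(t)\vt_t(x)\,dt$ for $x\in N\cap L^2$ and $\rho\in C_c^\infty(0,\infty)$.

The inductive limit of the Hilbert algebra $N\cap L^2$ under the $\vt_t$ gives a semifinite algebra $(\tilde N,\tau)\supset(N,\tau)$ with a continuous trace-preserving automorphism group $\alpha$ that extends $\vt$. We denote its generator by $\delta$ as well, and the trace-preserving conditional expectation onto $N$ by $\E$.

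\para{}\label{calc}
Let $h\in L^2$ be self-adjoint. Left and right multiplication by $h$ are commuting self-adjoint operators on $L^2$. We write $m[x]$ for the result of applying a Borel function $m(\lambda,\mu)$ of this pair to $x\in L^2$. We use two standard facts. If $\phi$ is $1$-Lipschitz, then $\|[\phi(h),x]\|_2\le\|[h,x]\|_2$ for $x\in N\cap L^2$. If $h\in\cD$, $g'\in C_c^\infty(\R)$ and $g(0)=0$, then $g(h)\in\cD$ and
\[
\delta g(h)=g^{[1]}[\delta h],\qquad g^{[1]}(\lambda,\mu)=\frac{g(\lambda)-g(\mu)}{\lambda-\mu},
\]
with $g'$ on the diagonal. The latter follows from Duhamel's formula for $e^{is\vt_t(h)}-e^{ish}$.

\para{}
For self-adjoint $b\in N\cap L^2$, the equation $u^b_t=1+i\int_0^tu^b_s\vt_s(b)\,ds$ defines a unitary cocycle, and $\|u^b_t-u^{b'}_t\|_2\le t\|b-b'\|_2$. By continuity we obtain unitary cocycles $u^b$ for all self-adjoint $b\in L^2$. For bounded $x\in\C1+\cD$, with $\delta1=0$, we have
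\begin{equation}\label{pert}
u^b_t\vt_t(x)(u_t^{b'})^*-x=\int_0^tu^b_s\,\vt_s(\delta x+ibx-ixb')\,(u_s^{b'})^*\,ds .
\end{equation}

\section{Prerequisites on left dilations and cocycles}\label{pre}

Let $E^\odot$ be a product system over a factor $\cB$. A \emph{left dilation} of $E^\odot$ is a module $L\ne0$ with unitaries $L\odot E_t\to L$, written $x\odot y\mapsto xy$, that are associative with respect to the product of $E^\odot$. It defines a semigroup on $\sB^a(L)$ by $\vt_t(a)(xy)=(ax)y$. A semigroup has product system $E^\odot$ exactly when it arises in this way; see \cite[Section 2]{Ske09}.

We call $E^\odot$ \emph{continuous} if it has some left dilation for which $\vt$ is continuous. The existence theorem of \cite{Ske16} provides such a dilation for the strongly full, countably generated, strongly continuous product systems, which are defined there intrinsically by means of sections. We need nothing else about continuity.

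\begin{defi}
Let $\vt$ be an $E_0$-semigroup on $N$. A projection $p\in N$ \emph{can be fixed} if there is a cocycle $c$ with $c_0=p$, $c_tc_t^*=p$ and $c_t^*c_t=\vt_t(p)$ for all $t\ge0$.
\end{defi}

In that case $a\mapsto c_t\vt_t(a)c_t^*$ is an $E_0$-semigroup on $pNp$.

\begin{lem}\label{fix}
\begin{enumerate}
\item The class of projections that can be fixed is closed under Murray--von Neumann equivalence and under countable orthogonal sums.
\item If $\vt$ comes from a left dilation of $E^\odot$ to $L$, and if $p\ne0$ can be fixed, then the resulting $E_0$-semigroup on $\sB^a(pL)$ has product system $E^\odot$.
\end{enumerate}
\end{lem}

\begin{proof}
If $w^*w=p$, then $wc_t\vt_t(w^*)$ fixes $ww^*$. If $c^n$ fixes $p_n$ and $p=\sum p_n$, then $c_t=\sum c^n_t$ satisfies the algebraic conditions for $p$. It is weakly continuous because each $p_nc_t$ is. It is then $*$-strongly continuous because $c_t^*c_t$ and $c_tc_t^*$ are weakly continuous.

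For Part 2, the maps $x\odot y\mapsto c_t(xy)$ are unitaries $pL\odot E_t\to pL$. For $y\in E_s$ and $z\in E_t$ we have $c_t\bigl((c_s(xy))z\bigr)=c_t\vt_t(c_s)(xyz)=c_{s+t}(x(yz))$. So they form a left dilation, and it induces $c_t\vt_t(\cdot)c_t^*$.
\end{proof}

\section{Velocity and spectral projections}\label{vel}

For self-adjoint $h\in\cD$ put $\sigma^h_s=\Ad e^{ish}$, and let $Q_h$ be the projection of $L^2$ onto the fixed vectors of $\sigma^h$. The \emph{velocity} of $h$ is
\[
v(h):=Q_h\,\delta h=\lim_{S\to\infty}\frac1S\int_0^S\sigma^h_s(\delta h)\,ds .
\]
It is self-adjoint and commutes with $h$. If $h$ is smooth, then $\|v(h)\|_q\le\|\delta h\|_q$ for $2\le q\le\infty$. In that case the smooth self-adjoint element $b=-\frac1S\int_0^S\int_0^s\sigma^h_u(\delta h)\,du\,ds$ satisfies
\begin{equation}\label{avg}
\delta h+i[b,h]=\frac1S\int_0^S\sigma^h_s(\delta h)\,ds .
\end{equation}
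We measure the velocity by
\[
\Phi(h):=\|v(h)f(h)\|_1,\qquad f(\lambda):=\min(\lambda^2,1).
\]
Since averaging decreases the $L^1$-norm, $\Phi(h)$ is the infimum over $S$ of the numbers $\|\frac1S\int_0^S\sigma_s^h(\delta h)\,ds\,f(h)\|_1$. Each of them is continuous in $h$. Hence \emph{$\Phi$ is upper semicontinuous} on the self-adjoint part $\cD_{sa}$ of $\cD$.

In the next proof we average over the spectral parameter, a device familiar from Connes \cite{Con76}. The generators of the cocycles we construct need not converge. The cocycles themselves do, because the generators change only on ever smaller spectral subspaces.

\begin{prop}\label{zero}
Let $h\in\cD_{sa}$ with $\Phi(h)=0$. Then $p=1_{(a,\infty)}(h)$ can be fixed for almost every $a>0$.
\end{prop}

\begin{proof}
Let $\nu$ be the finite symmetric measure on $\R^2$ with $\|m[\delta h]\|_2^2=\int|m|^2d\nu$. The hypothesis says that $\nu$ vanishes on $\{(\lambda,\lambda):\lambda\neq0\}$. For $0<r<a/2$ put $e_r=1_{[a-2r,a+2r]}(h)$ and
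\[
\kappa_r(a)^2=\tau(e_r)\int_{|\lambda-a|\le2r}\frac{d\nu(\lambda,\mu)}{(r+|\lambda-\mu|)^2}.
\]
For $a_0>2r$, the Cauchy--Schwarz inequality and Fubini's theorem give
\[
\Bigl(\int_{2a_0}^\infty\kappa_r(a)\,da\Bigr)^2\le16\,\tau\bigl(1_{[a_0,\infty)}(h)\bigr)\int_{\lambda\ge a_0}\frac{r^2\,d\nu}{(r+|\lambda-\mu|)^2}.
\]
This tends to $0$ with $r$, by dominated convergence. So for almost every $a$ we have $\liminf_{r\to0}\kappa_r(a)=0$, and $a$ is not an eigenvalue of $h$. Fix such an $a$. Then $\tau(e_r)\to0$.

Let $A_r$ be the set of all $(\lambda,\mu)$ with $(\lambda-a)(\mu-a)<0$ and $|\lambda-\mu|>r$. Define
\[
b_r=\frac{1_{A_r}}{i(\lambda-\mu)}[\delta h].
\]
This is a self-adjoint element of $L^2$. Write $u^r$ for its cocycle.

Let $g_0\colon\R\to[0,1]$ be smooth, zero on $(-\infty,-2]$ and constant on $[2,\infty)$. Put $g=g_0((\cdot-a)/r)$. By \ref{calc},
\[
\delta g(h)+i[b_r,g(h)]=m[\delta h],\qquad m=g^{[1]}(1-1_{A_r}).
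\]
We have $|m|\le C(r+|\lambda-\mu|)^{-1}$, with $C$ depending only on $g_0$. Moreover, $m$ vanishes unless $\lambda$ or $\mu$ is within $2r$ of $a$. Thus $m[\delta h]=e_rm[\delta h]+(1-e_r)m[\delta h]e_r$, and H\"older's inequality gives
\begin{equation}\label{L1}
\|\delta g(h)+i[b_r,g(h)]\|_1\le2C\kappa_r(a).
\end{equation}

First take $g_0$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and put $x=1-g(h)$. For $r'<r$ we have $A_{r'}\setminus A_r\subset[a-r,a+r]^2$, so $b_{r'}x=b_rx$. By \eqref{pert} and \eqref{L1}, $\|u^{r'}_t\vt_t(x)(u^r_t)^*-x\|_1\le2Ct\kappa_r(a)$. As $\|1-x\|_1\le\tau(e_r)$, it follows that
\[
\|u^{r'}_t-u^r_t\|_1\le2\tau(e_r)+2Ct\kappa_r(a)\qquad\text{for all }r'<r .
\]
Therefore $u^r$ converges $*$-strongly as $r\to0$, locally uniformly in $t$, to a unitary cocycle $u$.

Next take $g_0$ equal to $1$ on $[2,\infty)$. Then $\|g(h)-p\|_1\le\tau(e_r)$, and in the same way
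\[
\|u^r_t\vt_t(p)(u^r_t)^*-p\|_1\le2\tau(e_r)+2Ct\kappa_r(a).
\]
Hence $u_t\vt_t(p)u_t^*=p$, and $c_t=pu_t$ fixes $p$.
\end{proof}

\section{Coupling opposite velocities}\label{coup}

This section is devoted to the following lemma.

\begin{lem}\label{coupling}
For all $K,\ve>0$ there is $C>0$ with the following property. Let $h$ be smooth and self-adjoint with
\begin{equation}\label{hyp}
\|h\|_2,\ \|\delta h\|_2,\ \|\delta h\|_4\le K,\qquad\Phi(h)\ge\ve .
\end{equation}
Then for every sufficiently small $\eta>0$ there is a smooth self-adjoint $k\in N$ such that
\[
\|k\|_q+\eta\|\delta k\|_q\le C\quad(q=2,\infty),\qquad\|[h,k]\|_2\le C\eta,\qquad\|[v(h),k]\|_2\ge C^{-1}.
\]
\end{lem}

Comparison of projections gives a partial isometry $w$ with the last two properties, but $w$ may oscillate arbitrarily fast under $\vt$. Now multiplication by $e^{ish}$ shifts frequencies at a rate given by the velocity. So among the elements $e^{ish}we^{-is'h}$ there should be many with a part of low frequency. We collect all these parts in a single matrix over a crossed product, and take for $k$ a random combination of its entries. The lower bound comes from a commutator identity of the kind used by Kato \cite{Kat68}.

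Throughout, $v=v(h)$, $h'=\delta h$ and $X=h/\eta$. \emph{Constants}, in particular $c$ and $C$, are positive and depend only on $K$ and $\ve$. The value of $C$ may change from line to line. The symbols $O(\eta)$ and $o(1)$ refer to $\eta\to0$ for fixed $h$. They are uniform in the objects $w$ and $S$ below, which are chosen after $\eta$.

\para{A normalization.}\label{norm}
We may assume that $\|h'-v\|_2\le\ve_0$, for a constant $\ve_0$ to be specified in \ref{entries}. Indeed, take $b$ as in \eqref{avg} for a long average, and perturb $\vt$ by $u^b$. The new generator is $\delta+i[b,\cdot]$. The smooth elements and $v$ are unchanged, \eqref{hyp} persists, and $\eta\|\delta k\|_q$ changes by at most $2\eta\|b\|\,\|k\|_q$.

\para{A rough coupling.}
Differentiating $\tau(\vt_t(h)^{n+1})$ gives $\tau(h^nh')=0$ for $n\ge1$. Hence $\tau(g(h)v)=\tau(g(h)h')=0$ for every Borel function with $|g(\lambda)|\le|\lambda|$. Partition $\R$ into intervals of length $\eta$, and let $p_i$ be the corresponding spectral projections of $h$. For the positive and negative parts $v_\pm$ of $v$ we obtain
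\[
\tau(p_if(h)v_+)=\tau(p_if(h)v_-)=:m_i,\qquad\sum_im_i\ge\ve/2 .
\]
Put $\ve_1=\ve/(4K^2)$, $e_i^\pm=p_i1_{[\ve_1,\infty)}(\pm v)$ and $d_i=\min_\pm\tau(e_i^\pm)$. Then
\[
m_i\le\ve_1\tau(p_if(h))+d_i^{1/2}\|p_iv\|_2 .
\]
Summing, we find $(\sum d_i)^{1/2}\ge\ve/(4K)$. As $N$ is a factor, there are partial isometries $w_i\in e_i^+Ne_i^-$ with $\|w_i\|_2^2=d_i$. Their sum $w$ is a partial isometry with
\begin{equation}\label{w}
\begin{gathered}
\frac{\ve}{4K}\le\|w\|_2\le\frac K{\ve_1},\qquad\|[X,w]\|_2\le\|w\|_2,\\
ww^*\le1_{[\ve_1,\infty)}(v),\qquad w^*w\le1_{(-\infty,-\ve_1]}(v).
\end{gathered}
\end{equation}

\para{The matrix.}
For $x\in\tilde N$ or $L^2(\tilde N)$ write $x_t=\alpha_{\eta t}(x)$. On $L^2(\R,L^2(\tilde N))$ let $x\in\tilde N$ act as multiplication by $t\mapsto x_t$, and let $H=-i\,d/dt$. Then $e^{itH}xe^{-itH}=x_t$ and $i[H,X]=h'$. These operators generate the crossed product $P$. For its canonical trace $\hat\tau$, the space $L^2(P)$ consists of the elements
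\[
B=\int B(t)e^{itH}dt\qquad\text{with}\qquad\hat\tau(B^*B)=\int\|B(t)\|_2^2\,dt<\infty .
\]
In particular, $xg(H)$ and $g(H)x$ have $2$-norm $(2\pi)^{-1/2}\|g\|_{L^2(\R)}\|x\|_2$.

Let $S>0$. On $P\,\bar\otimes\,\sB(\C\oplus L^2[-S,S])$ we use the trace $\Tr=S^{-1}\hat\tau\otimes\mathrm{tr}$, with $2$-norm $\|\cdot\|_\Tr$. Put $R=(1+iH)^{-1}$, and let $W$ be the column
\[
(W\xi)(s)=Re^{isX}\xi,\qquad s\in[-S,S].
\]
Operators on $L^2(\R,L^2(\tilde N))$ multiply columns and matrices entrywise. For $x\in\tilde N\cap L^2(\tilde N)$ and $|g|\le1$ we have
\begin{equation}\label{Wx}
\|Wx\|_\Tr=\|x\|_2,\qquad\|xg(H)W\|_\Tr\le\|x\|_2 .
\end{equation}
The operator norm of $W$ may grow with $S$, so we damp it. For a constant $\gamma$, to be fixed in \ref{lower}, define
\[
Y=(1+\gamma W^*W)^{-1},\qquad\Xi=WY,\qquad Z=\Xi w\Xi^*,\qquad Z_1=RZR^*.
\]
Then $\|\Xi\|\le\gamma^{-1/2}$, and $\|\Xi x\|_\Tr\le\|x\|_2$ because $\Xi^*\Xi\le W^*W$. With \eqref{Wx} this gives
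\begin{equation}\label{Z}
\|Z\|_\Tr\le C,\qquad\|xg(H)Z\|_\Tr+\|Zg(H)x\|_\Tr\le C\|x\|_2 .
\end{equation}
As $R$ and $HR$ are contractions, it follows that
\begin{equation}\label{Z1}
\|Z_1\|_\Tr+\|[H,Z_1]\|_\Tr\le C,\qquad\|xZ_1\|_\Tr+\|Z_1x\|_\Tr\le C\|x\|_2 .
\end{equation}

\para{The lower bound.}\label{lower}
We claim that there are constants $\gamma$ and $c$ such that, for small $\eta$ and then large $S$,
\begin{equation}\label{low}
\|[h',Z_1]\|_\Tr^2\ge2c .
\end{equation}

Let $\psi(t)=\frac14(1+|t|)e^{-|t|}$ and $\Theta(\omega)=\int\psi(t)\frac{e^{it\omega}-1}{it}\,dt$. Then $\Theta'(\omega)=(1+\omega^2)^{-2}$ and $|\Theta|\le\pi/4$. We have
\[
i[\Theta(H),X]=\int\psi(t)\frac{X_t-X}{t}\,e^{itH}dt=h'\,\Theta'(H)+\int\phi(t)e^{itH}dt,
\]
where $\phi(t)=\psi(t)\int_0^1(h'_{ut}-h')\,du$. Multiplying the last integral by $iH$ on the right replaces $\phi$ by $-\partial_t\phi$. Multiplying it on the left replaces $\phi$ by $\eta\delta\phi-\partial_t\phi$. The function $\psi$ is $C^2$ and decays exponentially with its derivatives, and $h$ is smooth. So the integral has norm $O(\eta)$ even after multiplication by $1-iH$ on the left and $1+iH$ on the right. Since also $\|[H,h']\|=O(\eta)$, we obtain
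\begin{equation}\label{j}
i[\Theta(H),X]=R^*jR,\qquad\|j-R^*h'R\|=O(\eta),
\end{equation}
for a self-adjoint $j\in P$.

Put $H_s=e^{-isX}He^{isX}=H+sv_s$, where $v_s=\frac1s\int_0^se^{-iuX}h'e^{iuX}du$. Then $v_s\to v$ in $L^2$ as $s\to\pm\infty$. By \eqref{j},
\[
\Delta:=W^*jW=\int_{-S}^S\frac d{ds}\Theta(H_s)\,ds=\Theta(H_S)-\Theta(H_{-S}).
\]
In particular $\|\Delta\|\le\pi/2$. Write $e^{itH_s}=U_s(t)e^{itH}$. The unitaries $U_s(t)\in\tilde N$ solve $\partial_tU_s(t)=iU_s(t)\,(sv_s)_t$. Hence $\|U_{\pm S}(t/S)-1\|_2\le K|t|$, and $\|U_{\pm S}(t/S)-e^{\pm itv}\|_2\to0$ as $S\to\infty$. The rescaled coefficients
\[
D_S(t):=S^{-1}\Delta(t/S)=\psi(t/S)\,\frac{U_S(t/S)-U_{-S}(t/S)}{it}
\]
therefore satisfy $\|D_S(t)\|_2\le K$ and $\|D_S(t)\|\le|t|^{-1}$, and they converge in $L^2$ to $\sin(tv)/(2t)$. It follows that
\begin{equation}\label{Dw}
\|\Delta w\|^2_\Tr,\ \|w\Delta\|_\Tr^2\le\int\min\bigl(K^2,\ t^{-2}\|w\|_2^2\bigr)\,dt\le C .
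\end{equation}
By dominated convergence,
\[
\Tr(w^*\Delta w\Delta)=\int\tau\bigl(D_S(t)^*w^*D_S(t)w_{t/S}\bigr)dt\ \longrightarrow\ \int\frac{\tau\bigl(\sin(tv)w^*\sin(tv)w\bigr)}{4t^2}\,dt .
\]
For $a>0>b$ one has $\int t^{-2}\sin(at)\sin(bt)\,dt=-\pi\min(a,|b|)$. So by \eqref{w} and the spectral theorem, the limit is at most $-\frac\pi4\ve_1\|w\|_2^2$. Thus there is a constant $c$, independent of $\gamma$, with $\Tr(w^*\Delta w\Delta)\le-3c$ for all large $S$. We fix such an $S$.

Put $\tilde w=YwY$, so that $Z=W\tilde wW^*$. From $(1-Y)^2\le\gamma W^*W$ and \eqref{Wx} we get $\|\tilde w-w\|_\Tr\le2\gamma^{1/2}\|w\|_2$. By \eqref{Dw} and the bound on $\|\Delta\|$, we may fix the constant $\gamma$ so small that
\[
\Tr(Z^*jZj)=\Tr(\tilde w^*\Delta\tilde w\Delta)\le-2c .
\]
By \eqref{Z} and \eqref{j}, the left side is $\Tr(Z_1^*h'Z_1h')+O(\eta)$. Since $\|[h',Z_1]\|_\Tr^2\ge-2\,\Tr(Z_1^*h'Z_1h')$, this proves \eqref{low}.

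\para{Locality.}
We must check that the damping has not destroyed the approximate commutation with $X$. Let $X^\flat$ be any bounded self-adjoint operator on $L^2(\R,L^2(\tilde N))$, and form $W^\flat,Y^\flat,\Xi^\flat$ from it as above. Let $T$ be a bounded operator that preserves the domain of $H$, such that $XT=TX^\flat$ and $T'=i[H,T]$ is bounded. From $[R,T]=-RT'R$ and $[R^*,T]=R^*T'R^*$ we obtain
\[
WT-TW^\flat=-RT'W^\flat,\qquad W^*T-TW^{\flat*}=W^*T'R^* .
\]
Hence $YT-TY^\flat=-\gamma YW^*(T'R^*-RT')\Xi^\flat$. With $\Pi=\gamma WYW^*$, which satisfies $0\le\Pi\le1$, this gives
\begin{equation}\label{loc}
\Xi T-T\Xi^\flat=-\bigl(\Pi\,T'R^*+(1-\Pi)RT'\bigr)\Xi^\flat .
\end{equation}
In particular,
\begin{equation}\label{locn}
\|R\Xi T-TR\Xi^\flat\|\le C\|T'\| .
\end{equation}
The computation remains valid with the roles of $X$ and $X^\flat$ exchanged.

Take $T=X^\flat=X$, so that $T'=h'$. By \eqref{loc} and \eqref{Z},
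\[
\|(\Xi X-X\Xi)w\Xi^*\|_\Tr\le\|h'R^*Z\|_\Tr+\|h'Z\|_\Tr\le C .
\]
The same holds with $w^*$ in place of $w$, and $\|\Xi[X,w]\Xi^*\|_\Tr\le C$ by \eqref{w}. Thus $\|[X,Z]\|_\Tr\le C$. Using $[X,R]=Rh'R$ and \eqref{Z} once more, we get
\begin{equation}\label{shell}
\|[X,Z_1]\|_\Tr\le C .
\end{equation}

Now take $X^\flat=X$, and let $T$ be multiplication by $e^{i\omega t}$. Conjugation by $T^*$ is the dual action. It preserves the trace, fixes $w$, and multiplies $B(t)$ by $e^{i\omega t}$. Since $Z_1=(R\Xi)w(R\Xi)^*$, we obtain from \eqref{locn} that $\|T^*Z_1T-Z_1\|_\Tr\le C|\omega|$. Write $Z_1^{s,s'}\in L^2(P)$ for the entries of $Z_1$. Dividing by $\omega$ and applying Fatou's lemma, we find
\begin{equation}\label{delay}
S^{-1}\iiint t^2\,\|Z_1^{s,s'}(t)\|_2^2\,dt\,ds\,ds'\le C .
\end{equation}

\para{The entries.}\label{entries}
As an operator on $L^2(\R,L^2(\tilde N))$, an element $B$ of $P\cap L^2(P)$ has the integral kernel $(t,t')\mapsto B(t'-t)_t$. Let $m,n\ge1$ and $I=[n,n+m]$. For $\theta=(s,s',t,t')\in[-S,S]^2\times I^2$ put
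\[
z_\theta=Z_1^{s,s'}(t'-t)_t\in L^2(\tilde N),\qquad d\theta=\frac{ds\,ds'\,dt\,dt'}{Sm}.
\]
This is the kernel of $1_IZ_11_I$. If $B_\theta$ is defined in the same way for any matrix $B$, then
\begin{equation}\label{restr}
\int\|B_\theta\|_2^2\,d\theta=S^{-1}\iiint\Bigl(1-\frac{|u|}m\Bigr)_+\|B^{s,s'}(u)\|_2^2\,du\,ds\,ds'\le\|B\|_\Tr^2 .
\end{equation}
We record five estimates. In them, $C$ is independent of $m$ and $n$.

\smallskip
(a) $\int\bigl(\|z_\theta\|_2^2+\|\eta\delta z_\theta\|_2^2\bigr)d\theta\le C$. This follows from \eqref{Z1}, because $e^{iuH}Z_1e^{-iuH}$ has kernel $\alpha_{\eta u}(z_\theta)$.

\smallskip
(b) $\int z_\theta z_\theta^*\,d\theta\le C1$ and $\int z_\theta^*z_\theta\,d\theta\le C1$. Indeed, for fixed $t$ the element $xz_\theta$ is the kernel of $x_{-t}Z_1$ at $\theta$. Integrating first over $s,s',t'$ and using \eqref{Z1}, we get $\int\|xz_\theta\|_2^2\,d\theta\le C\|x\|_2^2$. This is the first inequality. For the second, fix $t'$ and use $Z_1x_{-t'}$.

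\smallskip
(c) $\int\|[X,z_\theta]\|_2^2\,d\theta\le C(m+n)^2$. The kernel of $[X,Z_1]$ is $X_tz_\theta-z_\theta X_{t'}$, and $\|X_t-X\|_2\le K|t|$. So this follows from \eqref{shell} and (b).

\smallskip
(d) $\int\|z_\theta-\E z_\theta\|_2^2\,d\theta\le Cn^{-2}$. To see this, let $X^\flat$ be multiplication by $1_{\{t\ge0\}}X_t$, and let $T$ be multiplication by $\min(1,t_+/n)$. By \eqref{locn} with the roles exchanged,
\[
\|1_IR\Xi-1_IR\Xi^\flat T\|\le C/n .
\]
The operators $R$, $X^\flat$ and $Tx$, for $x\in N$, belong to $N\,\bar\otimes\,\sB(L^2(\R))$. Put $A=1_IR\Xi w$ and $B=1_IR\Xi w^*w$, and write $\E$ also for $\E\otimes\id$. Then $\|A-\E A\|$ and $\|B-\E B\|$ are at most $C/n$. For the trace $(Sm)^{-1}\tau\otimes\mathrm{tr}$, the $2$-norms of $A$ and $B$ are $\|R\Xi w\|_\Tr$ and $\|R\Xi w^*w\|_\Tr$, both at most $C$. So $1_IZ_11_I=AB^*$ is within $C/n$ of $(\E A)(\E B)^*$ in that $2$-norm, and (d) follows.

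\smallskip
For the last estimate let $\phi_\ell(\lambda)=\max(-\ell,\min(\lambda,\ell))$. Note that $\|x-\phi_\ell(x)\|_2\le\|x\|_4^2/\ell$ for self-adjoint $x$. So $y=\phi_\ell(v)$ satisfies $\|h'-y\|_2\le\ve_0+K^2/\ell$. No constant so far depends on $\ve_0$. By \eqref{low} and \eqref{Z1}, we may therefore fix the constants $\ve_0$ and $\ell$ so that $\|[y,Z_1]\|_\Tr^2\ge c$. Since $\|y\|\le\ell$, \eqref{delay} shows that the loss in \eqref{restr} for $B=[y,Z_1]$ is at most $C/m$. Fix the constant $m$ so that it is at most $c/4$. The kernel of $[y,Z_1]$ is $y_tz_\theta-z_\theta y_{t'}$, and $\sup_{t\in I}\|y_t-y\|_2=o(1)$. By (b) we obtain:

\smallskip
(e) $\int\|[y,z_\theta]\|_2^2\,d\theta\ge c/2$ for each fixed $n$ and all small $\eta$.

\begin{proof}[Proof of Lemma \ref{coupling}]
Let $z_i\in L^2(\tilde N)$ be the coefficients of $\theta\mapsto z_\theta$ in an orthonormal basis of $L^2(d\theta)$. Put $z=\sum g_iz_i$, with independent standard complex Gaussian variables $g_i$. The integrals in (a), (c), (d) and (e) are the mean values of the corresponding squared norms for $z$. The mean value of $\|z\|_4^4$ is
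\[
\tau\Bigl(\bigl({\textstyle\sum} z_iz_i^*\bigr)^2\Bigr)+\tau\Bigl(\bigl({\textstyle\sum} z_i^*z_i\bigr)^2\Bigr),
\]
which is at most $C$ by (a) and (b). The second moment of $\|[y,z]\|_2^2$ is at most twice the square of its mean. By the Paley--Zygmund inequality, it reaches half its mean with probability at least $1/8$. Applying Markov's inequality to the other quantities, we find one $z$ with
\begin{gather*}
\|z\|_2+\|z\|_4+\|\eta\delta z\|_2\le C,\qquad\|z-\E z\|_2\le C/n,\\
\|[X,z]\|_2\le Cn,\qquad\|[y,z]\|_2\ge C^{-1}.
\end{gather*}
Here $C$ is independent of $n$. Passing to the real or the imaginary part, we may assume $z=z^*$.

Put $k_0=\phi_n(\E z)\in N$ and $k=\int\rho(u)\vt_{\eta u/n}(k_0)\,du$, for a fixed probability density $\rho\in C_c^\infty(0,1)$. Then $k$ is smooth and self-adjoint. We have $\|k_0-z\|_2\le C/n$, and hence $\|k-z\|_2\le C/n$. Fix the constant $n$ so large that $\|[y,k]\|_2\ge\frac12\|[y,z]\|_2$. By \ref{calc}, $\|[v,k]\|_2\ge\|[y,k]\|_2$, and
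\[
\|[X,k]\|_2\le\|[X,k_0]\|_2+2K\|k_0\|/n\le\|[X,z]\|_2+2K .
\]
Finally, $\|k\|_q+\eta\|\delta k\|_q\le Cn\|k_0\|_q$, with $\|k_0\|\le n$ and $\|k_0\|_2\le C$.
\end{proof}

\section{Generic elements have no velocity}\label{gen}

We now perturb $h$ by the coupling. The effect on the velocity grows linearly with the time during which the perturbation acts, as in Fermi's golden rule. The cost in the graph norm does not grow.

\begin{prop}\label{generic}
The set of all $h\in\cD_{sa}$ with $\Phi(h)=0$ is a dense $G_\delta$.
\end{prop}

\begin{proof}
The sets $\{\Phi<\ve\}$ are open. By Baire's theorem it suffices to show that each smooth self-adjoint $h_0$ lies in their closures. For $\Lambda\ge1$ and smooth self-adjoint $h$ put
\[
\cF(h)=\|v(h)\|_2^2+\Lambda\,\cN(h-h_0),\qquad\cN(x)=\|x\|_2^2+\|\delta x\|_2^2+\|\delta x\|_4^4 .
\]
Consider those $h$ with $\cF(h)\le\cF(h_0)$. They satisfy $\cN(h-h_0)\le\|v(h_0)\|_2^2/\Lambda$, so they are as close to $h_0$ as we wish if $\Lambda$ is large. They also satisfy the norm bounds in \eqref{hyp}, for some $K$ depending only on $h_0$. We shall show that if such an $h$ has $\Phi(h)\ge\ve$, then $\cF$ can be lowered by an amount that depends only on $K$, $\ve$ and $\Lambda$. As $\cF\ge0$, this can be repeated only finitely often, and we arrive at an $h$ with $\Phi(h)<\ve$.

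So assume \eqref{hyp}, and let $k$ be given by Lemma \ref{coupling}. We keep the notation $v,h',X,x_t$ and the conventions on constants from Section \ref{coup}, now for the unperturbed semigroup. Let $\mu$ be the joint spectral measure, at the vector $k$, of the commuting self-adjoint operators $[X,\cdot]$ and $[v,\cdot]$ on $L^2$. Call its variables $\xi$ and $\zeta$. Since $\|[v,[v,k]]\|_2\le4K^2\|k\|$, we have
\[
\int(1+\xi^2+\zeta^4)\,d\mu\le C,\qquad\int\zeta^2\,d\mu\ge C^{-1}.
\]
The integral of $\zeta^2$ over the complement of $A=\{t_0|\zeta|\ge1+|\xi|\}$ is at most $C/t_0^2$. We fix a large constant $t_0$, and conclude by H\"older's inequality that $\int_A|\zeta|\,d\mu\ge C^{-1}$.

\smallskip
\emph{A resonant translate of $k$.} We claim that, locally uniformly in $s$ and $t$,
\begin{equation}\label{heis}
\|e^{isX_{-t}}-e^{is(X-tv)}\|_2=o(1).
\end{equation}
Indeed, $X_{-t}=X-th'+O(\eta)$ in $L^2$. By \eqref{avg}, $h'$ is as close as we wish to $v+i[h,b]$ for some smooth self-adjoint $b$. For fixed $b$ we have, in $L^2$,
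\[
X-tv-it[h,b]=e^{i\eta tb}(X-tv)e^{-i\eta tb}+O(\eta),\qquad e^{i\eta tb}=1+O(\eta).
\]
Now \eqref{heis} follows from Duhamel's formula.

Fix $S\ge1$, independent of $\eta$, and put $g_S(\xi)=|\int_0^Se^{is\xi}ds|^2$. Applying $\alpha_{-\eta t}$ and \eqref{heis}, we obtain, uniformly for $|t|\le t_0$,
\[
\Bigl\|\int_0^Se^{isX}[v,k_t]e^{-isX}ds\Bigr\|_2^2=\int\zeta^2g_S(\xi-t\zeta)\,d\mu+o(1).
\]
On $A$ we have $\int_{-t_0}^{t_0}\zeta^2g_S(\xi-t\zeta)\,dt\ge|\zeta|\int_{-1}^1g_S\ge|\zeta|S$. So for small $\eta$ there is $t\in[-t_0,t_0]$ with
\begin{equation}\label{res}
\Bigl\|\int_0^Se^{isX}[v,k_t]e^{-isX}ds\Bigr\|_2\ge c\sqrt S ,
\end{equation}
where the constant $c$ is independent of $S$.

\smallskip
\emph{The perturbation.} Put $\lambda=S^{-2}$, and in $\tilde N$ define
\[
h_\pm=h\pm\lambda\eta k_t,\qquad x_\pm=v\pm\lambda\eta\,\delta k_t,\qquad\sigma^\pm_s=\Ad e^{is(X\pm\lambda k_t)}.
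\]
We have $\delta h_\pm=x_\pm+(h'-v)$. The last term is approximated by elements $i[h,b]=i[h_\pm,b]+O(\eta)$, and $Q_{h_\pm}$ annihilates $[h_\pm,b]$. Hence $v(h_\pm)=Q_{h_\pm}x_\pm+o(1)$. As the unitary $\sigma_S^\pm$ fixes the range of $Q_{h_\pm}$, it follows that
\begin{equation}\label{gain}
\|v(h_\pm)\|_2^2\le\|x_\pm\|_2^2-\tfrac14\|\sigma_S^\pm(x_\pm)-x_\pm\|_2^2+o(1).
\end{equation}
Since $v$ commutes with $X$,
\[
\sigma^\pm_S(v)-v=\pm i\lambda\int_0^S\sigma^\pm_s([k_t,v])\,ds .
\]
Replacing $\sigma_s^\pm$ by $\Ad e^{isX}$ on the right causes an error of at most $C\lambda^2S^2=C\lambda$. Also $\|x_\pm-v\|_2\le C\lambda$. By \eqref{res}, therefore, $\|\sigma_S^\pm(x_\pm)-x_\pm\|_2\ge\lambda(c\sqrt S-C)$.

When we average over the two signs, the terms of odd order in $\lambda$ cancel in $\|x_\pm\|_2^2$ and in $\cN(h_\pm-h_0)$. Thus \eqref{gain} gives, for large $S$,
\[
\tfrac12\bigl(\cF(h_+)+\cF(h_-)\bigr)\le\cF(h)+C\Lambda\lambda^2-\tfrac14\lambda^2(c\sqrt S-C)^2+o(1).
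\]
Choose $S$, depending only on $K,\ve,\Lambda$, so that the right side is at most $\cF(h)-2\lambda^2+o(1)$. Then one of the two signs obeys this bound. For that sign,
\[
\tilde h=\alpha_{\eta t_0}(h_\pm)=\vt_{\eta t_0}(h)\pm\lambda\eta\,\vt_{\eta(t_0+t)}(k)
\]
is a smooth self-adjoint element of $N$. Since $\alpha$ preserves the trace and $h_0$ is smooth, $\cF(\tilde h)=\cF(h_\pm)+o(1)$. For small $\eta$ we obtain $\cF(\tilde h)\le\cF(h)-\lambda^2$, as required.
\end{proof}

\begin{rem}
Proposition \ref{generic} fails without factoriality. For the rotation flow on $L^\infty(\mathbb T)$ one has $v(h)=\delta h$ for every $h$.
\end{rem}

\section{$E_0$-Semigroups: The case of factors}\label{fac}

\begin{thm}\label{proj}
Let $\vt$ be an $E_0$-semigroup on a factor $N$ of any type. A projection $p\in N$ can be fixed if and only if $\vt_1(p)$ is equivalent to $p$.
\end{thm}

\begin{proof}
Necessity is clear. An infinite projection is equivalent to $1$, so it can be fixed by Lemma \ref{fix}. Let $p\ne0$ be finite with $\vt_1(p)\sim p$. Then $N$ is semifinite, with trace $\tau$ say. By uniqueness of the trace, $\tau\circ\vt_t=d(t)\tau$ with $d(t)\in(0,\infty]$. The function $d$ is multiplicative and lower semicontinuous, and $d(1)=1$. Hence $d\equiv1$.

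If $N$ is of type I, then the $\vt_t$ are automorphisms. They are implemented by a strongly continuous unitary group $(u_t)$, and $c_t=pu_t^*$ fixes $p$.

Let $N$ be of type II, and let $q$ be any finite projection. By Proposition \ref{generic} there are $h\in\cD_{sa}$ with $\Phi(h)=0$ arbitrarily close to $q$ in $L^2$. By Proposition \ref{zero}, $q'=1_{(a,\infty)}(h)$ can be fixed for some $a\in[\frac13,\frac23]$. Moreover,
\[
\|q'-q\|_2^2=\|q'(1-q)\|_2^2+\|(1-q')q\|_2^2\le9\|h(1-q)\|_2^2+9\|(1-h)q\|_2^2=9\|h-q\|_2^2 .
\]
So the traces of the projections that can be fixed are dense in $(0,\tau(1))$. Write $\tau(p)$ as the sum of a series of such numbers, and decompose $p$ accordingly. By Lemma \ref{fix}, $p$ can be fixed.
\end{proof}

This solves Problem A.

\begin{thm}\label{main}
Let $E^\odot$ be a continuous product system over a factor $\cB$, and let $F\neq0$ be a $\cB$-module. There is an $E_0$-semigroup on $\sB^a(F)$ with product system $E^\odot$ if and only if $F\odot E_1\cong F$ as right modules.
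\end{thm}

\begin{proof}
Necessity is contained in \eqref{basic}. For sufficiency, take a left dilation to $L$ with continuous $\vt$. Replacing $L$ by a countably infinite multiple, we may assume that $F=pL$ for a projection $p$ in the factor $\sB^a(L)$. Then $\vt_1(p)L\cong F\odot E_1\cong pL$, so $\vt_1(p)\sim p$. Now apply Theorem \ref{proj} and Lemma \ref{fix}.
\end{proof}

Modules over a II$_1$ factor are classified by their Murray--von Neumann dimension. So for $F=\cB$ we obtain the analogue of Arveson's existence theorem.

\begin{cor}
A continuous product system over a II$_1$ factor $\cB$ is the product system of an $E_0$-semigroup on $\cB$ if and only if $E_1$ has dimension one as a right module.
\end{cor}

An $E_0$-semigroup may have no fixed projection other than $0$ and $1$. So it is not evident that it has a counterpart on any corner. The next corollary says that it always does.

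\begin{cor}
Let $\cB$ be a II$_1$ factor. Every trace-preserving $E_0$-semigroup on $\cB\,\bar\otimes\,\sB(\ell^2)$ is cocycle equivalent to $\theta\otimes\id$ for an $E_0$-semigroup $\theta$ on $\cB$, which is unique up to cocycle equivalence. Consequently, a Morita equivalence between two II$_1$ factors induces a bijection between their cocycle equivalence classes of $E_0$-semigroups.
\end{cor}

\begin{proof}
Let $e_{ij}$ be the matrix units of $\sB(\ell^2)$, and let $c$ fix $e_{11}$. Then $u_t=\sum_ie_{i1}c_t\vt_t(e_{1i})$ is a unitary cocycle, and $\Ad u_t\circ\vt_t$ fixes every $e_{ij}$. So it has the form $\theta_t\otimes\id$. A cocycle relating $\theta\otimes\id$ to $\theta'\otimes\id$ commutes with the $e_{ij}$, and therefore lies in $\cB$. Finally, a Morita equivalence gives an isomorphism of the stabilizations, unique up to inner automorphisms.
\end{proof}

Recall that a \emph{Borel cocycle action} of $\R$ on $\cB$ consists of Borel families of automorphisms $\beta_t$ and unitaries $\omega(s,t)$, normalized at $0$, such that
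\[
\beta_s\beta_t=\Ad\omega(s,t)\circ\beta_{s+t},\qquad\omega(r,s)\omega(r+s,t)=\beta_r(\omega(s,t))\omega(r,s+t).
\]

\begin{cor}
For every Borel cocycle action of $\R$ on a factor $\cB$ there is a Borel family of unitaries $u_t\in\cB$ with $u_s\beta_s(u_t)\omega(s,t)=u_{s+t}$ for all $s,t$.
\end{cor}

\begin{proof}
For properly infinite algebras this is known; see \cite{Sut80} or \cite[Lemma 2.1]{MT16}. So there is such a family $\tilde u_t$ for $(\beta\otimes\id,\omega\otimes1)$ on $\cB\,\bar\otimes\,\sB(\ell^2)$. The automorphism group $\vt_t=\Ad\tilde u_t\circ(\beta_t\otimes\id)$ is Borel, hence continuous. For $p=1\otimes e_{11}$ we have $\vt_t(p)=\tilde u_tp\tilde u_t^*\sim p$. Let $c$ fix $p$, and extend it to a cocycle on $\R$ by $c_{-t}=\vt_{-t}(c_t^*)$. Then $u_t=c_t\tilde u_t$ is a unitary in the corner $\cB\otimes e_{11}$, and
\[
u_s\beta_s(u_t)\omega(s,t)=c_s\vt_s(c_t)\,\tilde u_{s+t}=u_{s+t}.\qedhere
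\]
\end{proof}

\begin{rem}
Theorem \ref{main} is a one-parameter phenomenon. Over $\R_+^2$, take $\cB=F=E_t=\C$ with the product twisted by $e^{is_1t_2}$. A left dilation to $F$ would make this nonsymmetric multiplier a coboundary, which is impossible. We do not decide Problem A for algebras with nontrivial center.
\end{rem}

\section{Endomorphisms: Arbitrary $C^*$-algebras}\label{cst}

In this section $\cB$ is any $C^*$-algebra, and modules are Hilbert $\cB$-modules of any size. The construction in \cite{Ske09} is an inductive limit along a unit vector, in the manner of Bhat and Skeide \cite{BS00}. All that such a limit needs is an isometry $F\to F\odot E$, and the isometry need not have an adjoint. The following lemma, in which we follow the approximation argument of Brown \cite{Bro77}, provides enough isometries.

\begin{lem}\label{emb}
Let $G$ be a full module and $b\in\cB$. Then there is an isometric module map from $\overline{b\cB}$ into the direct sum $G^\infty$ of countably many copies of $G$.
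\end{lem}

\begin{proof}
Let $a\ge0$. By fullness, $a^{1/2}$ is as close as we wish to some $\langle x,y\rangle$ with $x,y\in G^n$. For $r>0$ put $x'=x(r+\langle x,x\rangle)^{-1/2}$ and $e=\langle x',x'\rangle$. Then $0\le e\le1$ and $\|x(1-e)\|\le\sqrt r$. So the positive element
\[
a-\langle x'a^{1/2},x'a^{1/2}\rangle=a^{1/2}(1-e)a^{1/2}
\]
can be made arbitrarily small. Starting from $a=b^*b$ and iterating, we find $x_i\in G$ with $\sum_i\langle x_i,x_i\rangle=b^*b$ in norm. The required isometry is $bb'\mapsto(x_ib')_i$.
\end{proof}

\begin{thm}\label{Cstar}
For every full correspondence $E$ over a $C^*$-algebra $\cB$ there are a full module $F$ and a strict unital endomorphism of $\sB^a(F)$ whose multiplicity correspondence is $E$.
\end{thm}

\begin{proof}
The module $F_0=\bigoplus_{b\in\cB}\overline{b\cB}$ is full. So is $F_0\odot E$, since the left action on a correspondence is nondegenerate. Let $\mathfrak n\ge\#\cB$ be an infinite cardinal. By Lemma \ref{emb}, $F_0$ embeds isometrically into $(F_0\odot E)^{\mathfrak n}$. Since $\mathfrak n^2=\mathfrak n$, the module $F_1=F_0^{\mathfrak n}$ admits an isometry $j\colon F_1\to F_1\odot E$.

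Let $F$ be the inductive limit of the modules $F_1\odot E^{\odot n}$ along the isometries $j\odot\id_{E^{\odot n}}$. It contains $F_1$, so it is full. Tensoring the inductive system with $E$ shifts it by one step, and therefore $F\odot E\cong F$. The unital endomorphism $\vt(a)=a\odot\id_E$ is strict, because the compact operators on $F$ act nondegenerately on $F\odot E$. Its multiplicity correspondence is $F^*\odot{}_\vt F\cong F^*\odot F\odot E\cong E$.
\end{proof}

\section{Representations on prescribed spaces}\label{rep}

Problem 2 of \cite{Ske09} asks for nondegenerate representations, and it has a sharp form too. Let $E^\odot$ be a product system over a factor $\cB$. A normal nondegenerate representation $(\pi,(\rho_t))$ of $E^\odot$ on a separable Hilbert space $\mathcal K\ne0$ induces a semigroup $\theta$ on $\pi(\cB)'$ by
\[
\theta_t(a)\rho_t(x)=\rho_t(x)a\qquad(x\in E_t);
\]
see \cite[Section 9]{Ske09}. Call the representation \emph{continuous} if $\theta$ is continuous. For the existence of such representations on some Hilbert space, see \cite[Appendix B]{Ske16}.

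\begin{thm}
Suppose that $E^\odot$ has a continuous nondegenerate representation. A normal unital representation of $\cB$ on a separable Hilbert space $G\ne0$ extends to a continuous nondegenerate representation of $E^\odot$ on $G$ if and only if $E_1\odot G\cong G$ as representations of $\cB$.
\end{thm}

\begin{proof}
Necessity is the definition of nondegeneracy. For sufficiency, amplify the given representation of $E^\odot$, so that $G=p\mathcal K$ for a projection $p$ in the factor $\pi(\cB)'$. Then $\theta_1(p)\mathcal K\cong E_1\odot G\cong p\mathcal K$. By Theorem \ref{proj}, some $\theta$-cocycle $c$ fixes $p$. For $x\in E_s$ and $y\in E_t$ we have
\[
c_s\rho_s(x)\,c_t\rho_t(y)=c_s\theta_s(c_t)\rho_{s+t}(xy)=c_{s+t}\rho_{s+t}(xy).
\]
As $c_t$ commutes with $\pi(\cB)$ and maps $\theta_t(p)\mathcal K$ unitarily onto $G$, the maps $x\mapsto c_t\rho_t(x)|_G$ form a nondegenerate representation on $G$. It induces the continuous semigroup $c_t\theta_t(\cdot)c_t^*$.
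\end{proof}

\begin{thebibliography}{Ske09a}\small

\bibitem[Ale04]{Ale04} A.~Alevras, \emph{One parameter semigroups of endomorphisms of factors of type II$_1$}, J. Operator Theory \textbf{51} (2004), 161--179.

\bibitem[Arv89]{Arv89} W.~Arveson, \emph{Continuous analogues of Fock space}, Mem. Amer. Math. Soc. \textbf{80} (1989), no.~409.

\bibitem[Arv90]{Arv90} W.~Arveson, \emph{Continuous analogues of Fock space IV: Essential states}, Acta Math. \textbf{164} (1990), 265--300.

\bibitem[BS00]{BS00} B.V.R.~Bhat and M.~Skeide, \emph{Tensor product systems of Hilbert modules and dilations of completely positive semigroups}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{3} (2000), 519--575.

\bibitem[Bro77]{Bro77} L.G.~Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. \textbf{71} (1977), 335--348.

\bibitem[Con76]{Con76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

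\bibitem[Con81]{Con81} A.~Connes, \emph{An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\R$}, Adv. Math. \textbf{39} (1981), 31--55.

\bibitem[GK20]{GK20} L.~Ge and I.~Kachkovskiy, \emph{Ballistic transport for one-dimensional quasiperiodic Schr\"odinger operators}, arXiv:2009.02896.

\bibitem[HM26]{HM26} C.~Houdayer and A.~Marrakchi, \emph{The classification of flows on II$_1$ factors and Connes' bicentralizer problem}, arXiv:2609.11462.

\bibitem[Kat68]{Kat68} T.~Kato, \emph{Smooth operators and commutators}, Studia Math. \textbf{31} (1968), 535--546.

\bibitem[MS13]{MS13} O.T.~Margetts and R.~Srinivasan, \emph{Invariants for $E_0$-semigroups on II$_1$ factors}, Comm. Math. Phys. \textbf{323} (2013), 1155--1184.

\bibitem[MT16]{MT16} T.~Masuda and R.~Tomatsu, \emph{Rohlin flows on von Neumann algebras}, Mem. Amer. Math. Soc. \textbf{244} (2016); arXiv:1206.0955.

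\bibitem[Pop21]{Pop21} S.~Popa, \emph{On the vanishing cohomology problem for cocycle actions of groups on II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021); arXiv:1802.09964.

\bibitem[Pow88]{Pow88} R.T.~Powers, \emph{An index theory for semigroups of $*$-endomorphisms of $B(H)$ and type II$_1$ factors}, Canad. J. Math. \textbf{40} (1988), 86--114.

\bibitem[Ske06]{Ske06} M.~Skeide, \emph{A simple proof of the fundamental theorem about Arveson systems}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{9} (2006), 305--314.

\bibitem[Ske09]{Ske09} M.~Skeide, \emph{Unit vectors, Morita equivalence and endomorphisms}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009), 475--518; arXiv:math/0412231.

\bibitem[Ske09a]{Ske09a} M.~Skeide, \emph{$E_0$-semigroups for continuous product systems: The nonunital case}, arXiv:0901.1754.

\bibitem[Ske16]{Ske16} M.~Skeide, \emph{Classification of $E_0$-semigroups by product systems}, Mem. Amer. Math. Soc. \textbf{240} (2016); arXiv:0901.1798.

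\bibitem[Sut80]{Sut80} C.E.~Sutherland, \emph{Cohomology and extensions of von Neumann algebras II}, Publ. Res. Inst. Math. Sci. \textbf{16} (1980), 135--174.

\end{thebibliography}

\end{document}
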